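\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\e}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Fields of definition of complex reflection groups]{Finiteness of the fields of definition of complex hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A \emph{reflection} of complex hyperbolic space $\HH^n_\C$ is a nontrivial element of $\PU(n,1)$ of finite order that fixes a complex hyperplane, its \emph{mirror}. For $n\geq 2$, an arithmetic lattice containing a reflection comes from a Hermitian form over a CM field, which we call its \emph{field of definition}. The maximal real subfield is the adjoint trace field. We prove the following, for all dimensions at once.

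\begin{theorem}\label{main0}
As $n$ ranges over all integers $n\geq 2$, only finitely many fields occur as the adjoint trace field of an arithmetic lattice in $\PU(n,1)$ generated by reflections. Only finitely many CM fields occur as the field of definition of a cocompact such lattice.
\end{theorem}

\noindent Equivalently, if a cocompact arithmetic lattice of any dimension $n\geq2$ is defined over a field outside one fixed finite list, then its reflections generate a subgroup of infinite index.

Theorem \ref{main0} is deduced from a geometric statement that does not assume arithmeticity. A \emph{root} of a reflection is a vector $\alpha\in\C^{n,1}$ with $\ip\alpha\alpha=1$ orthogonal to its mirror. We view a set of reflections as a graph, joining two of them when their roots are not orthogonal. A connected set is \emph{real} if its members have order two and their roots can be chosen with real inner products. For $\mu\geq3$, call a lattice \emph{$\mu$-separated} if
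\begin{itemize}
\item its reflections have order at most $\mu$, and
\item any two of its reflections of order two either have a product of order at most $\mu$, or have mirrors at distance at least $1/\mu$.
\end{itemize}
Every cocompact lattice is $\mu$-separated for some $\mu$.

\begin{theorem}\label{main1}
There is a constant $C$, independent of $n\geq 2$, with the following property. Let $\Gamma\subset\PU(n,1)$ be a cocompact $\mu$-separated lattice generated by reflections. Then $\Gamma$ contains a connected set $\Theta$ of at most eight reflections which is not real and whose mirrors all meet one ball of radius $C\log\mu$. Two members of $\Theta$ have mirrors at positive distance, and together with a third member they generate a group that is not virtually solvable.
\end{theorem}

\noindent This also constrains non-arithmetic lattices. Let $\nu$ be the number of embeddings $\sigma$ of the adjoint trace field for which the Galois conjugate $\sigma(\Ad\,\Gamma)$ is unbounded. Arithmetic lattices have $\nu=1$.

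\begin{theorem}\label{main2}
For every $n\geq2$ there is $C_n$ such that the adjoint trace field of any cocompact lattice in $\PU(n,1)$ generated by reflections has degree at most $C_n\,\nu\log(2\nu)$.
\end{theorem}

The corresponding questions in real hyperbolic space have a long history, for which we refer to \cite{Bel}. The degree of the trace field of an arithmetic reflection group was bounded by Nikulin \cite{Nik1,Nik2} and by Agol, Belolipetsky, Storm and Whyte \cite{ABSW}, building on \cite{LMR,Agol}. Fisher and Hurtado \cite{FH} and Raimbault \cite{Rai} gave short proofs of a bound in each dimension, based on the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. Theorem \ref{main1} is a complex analogue of Nikulin's result that a Coxeter polyhedron has a ``narrow part''.

All of these arguments use the convex fundamental polyhedron bounded by the mirrors. Complex mirrors have real codimension two and bound nothing. Many complex reflection lattices are known \cite{DM,All,DPP}, including the classical non-arithmetic ones, and Stover \cite{Sto} proved finiteness theorems for certain arithmetic triangle groups in $\PU(2,1)$. Fisher and Hurtado suggest complex hyperbolic lattices generated by torsion as a direction for further work. We know of no earlier restriction on the fields that is independent of the dimension.

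In place of the polyhedron we use Gromov's local-to-global principle \cite[6.8.M]{Gro}, in the following form; see \cite{Pap} and \cite[Appendix A]{Oll}. The \emph{area} of a closed edge path in a $2$-complex is the least number of $2$-cells in a van Kampen diagram for it.

\begin{lemma}[Local-to-global principle]\label{LG}
For every $m$ there are $A_0$ and $C_0$ with the following property. Let $K$ be a finite simply connected combinatorial $2$-complex whose $2$-cells have at most $m$ sides. If every closed edge path of area at most $A_0$ has area at most its length, then every closed edge path has area at most $C_0$ times its length.
\end{lemma}

\noindent The idea of studying the quotient by a group of rotations through such a principle is due to Gromov, and was developed in \cite{DG,Cou}.

Here is an outline of the proof of Theorem \ref{main1}. Suppose that nearby mirrors always generate a group which is finite, or is a real reflection group times a finite group. We call such groups tame. The quotient of $\HH^n_\C$ by a tame group satisfies a linear isoperimetric inequality with an absolute constant, because a real Coxeter chamber is convex. Since $\Gamma$ is generated by reflections, Lemma \ref{LG} transfers this inequality to $\HH^n_\C/\Gamma$. This space is then Gromov hyperbolic and locally isometric to tame quotients, which is incompatible with compactness. The main difficulty comes from asking for constants independent of $n$. An element of a finite reflection group of large rank can move a point very little without being a product of reflections whose mirrors pass near that point. Proposition \ref{closure} deals with such elements.

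\medskip
\noindent{\bf Remark:} Our results fall short of a full analogue of the real theory in two ways. We do not bound $n$. Also, a non-cocompact arithmetic lattice containing a reflection is defined over an imaginary quadratic field, and we do not restrict that field.

\section{Proof of Theorem \ref{main1}}

Represent points of $X=\HH^n_\C$ by vectors with $\ip xx=-1$, and put $\cosh d(x,y)=|\ip xy|$. The curvature then lies in $[-4,-1]$. A reflection with root $\alpha$ and mirror $H_\alpha$ lifts to the linear map
$$v\mapsto v+(\zeta-1)\ip v\alpha\,\alpha,$$
where $\zeta\neq1$ is a root of unity. We always use this lift. We have $\sinh d(x,H_\alpha)=|\ip x\alpha|$, and $\cosh d(H_\alpha,H_\beta)=|\ip\alpha\beta|$ when $|\ip\alpha\beta|>1$.

In this section $\Gamma$ is as in Theorem \ref{main1}, all reflections belong to $\Gamma$, and $L=\log\mu$. \emph{The constants implied by $O(\cdot)$ are absolute.} Since $\Gamma$ is cocompact, each of its infinite subgroups contains a loxodromic element.

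We need two inequalities. The first follows from the four point condition for the $\mathrm{CAT}(-1)$ space $X$:
\begin{equation}\label{four}
d(a,o),\,d(b,o)\leq d(c,o)+1\quad\Longrightarrow\quad d(a,b)\leq\max\{d(a,c),d(b,c)\}+O(1).
\end{equation}
For the second, let $\pi$ be the projection to a complete totally geodesic subspace $Z$, and let the \emph{height} $h$ be the distance to $Z$. By Jacobi field comparison $\|d\pi\|\leq1/\cosh h\leq 2e^{-h}$. Integrating along a geodesic, on which $h$ is $1$-Lipschitz, gives
\begin{equation}\label{proj}
d(\pi a,\pi b)\leq 4\exp\Big(\frac{d(a,b)-h(a)-h(b)}2\Big).
\end{equation}

A finite subgroup generated by reflections fixes a point $p$ and acts on $p^\perp\cong\C^n$ as a finite unitary reflection group. We will use the following results about these groups; see \cite{LT}. Recall that $G(m,m',N)$ consists of the $N\times N$ monomial matrices whose nonzero entries are $m$-th roots of unity with product an $(m/m')$-th root of unity. Its roots have at most two nonzero coordinates.

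\begin{theorem}[Shephard--Todd]\label{ST}
A finite unitary reflection group is a product of irreducible ones acting on orthogonal subspaces. Each factor is one of $34$ exceptional groups or a group $G(m,m',N)$, where $G(1,1,N)$ acts on the sum-zero hyperplane of $\C^N$.
\end{theorem}

\begin{theorem}[Steinberg]\label{St}
An element $g$ of a finite unitary reflection group is a product of reflections of that group which fix every vector fixed by $g$.
\end{theorem}

\noindent Since $\Gamma$ is $\mu$-separated, the factors $G(m,m',N)$ occurring in $\Gamma$ may be taken with $m\leq\mu$.

\begin{definition}
A finite set $\Phi$ of reflections is \emph{tame} if one of the following holds.
\begin{enumerate}
\item $\Phi$ generates a finite group. Its \emph{core} $Z$ is then the fixed set of this group in $X$.
\item $\Phi$ has a real connected component $\Phi_0$ whose roots span a subspace containing a negative vector. Choose these roots with real inner products. The \emph{core} $Z$ is the real hyperbolic subspace of $X$ given by their real span.
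\end{enumerate}
A \emph{tame subgroup} is a subgroup $W$ generated by a tame set.
\end{definition}

In case (2), $W_0=\langle\Phi_0\rangle$ acts on $Z$ as an infinite discrete real reflection group, and we write $P\subset Z$ for a closed chamber. The remaining components generate a finite group $F$ that fixes $Z$ pointwise and commutes with $W_0$. In case (1) we put $P=Z$. In both cases $Z/W$ is isometric to the convex set $P$.

\begin{proposition}\label{nested}
If $\Phi\subset\Phi'$ are tame, then their cores intersect.
\end{proposition}

\begin{proof}
If $\langle\Phi\rangle$ is finite, it fixes a point of the core $Z'$ of $\Phi'$. Otherwise $\Phi_0\subset\Phi_0'$. The real structure of a connected set is unique up to a scalar, so $Z\subset Z'$.
\end{proof}

\begin{proposition}\label{walls}
There is an absolute constant $0<c<1$ such that the following holds with $\e=c/\mu$. In case (2), the reflections in the walls of $P$ at distance at most $\e$ from a given point $q\in P$ generate a finite group.
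\end{proposition}

\begin{proof}
Otherwise take a minimal set of such walls generating an infinite group. Its Coxeter diagram is not affine, because $\Gamma$ is cocompact. It is not a pair of ultraparallel walls if $c<1/2$, because $\Gamma$ is $\mu$-separated. So it is the diagram of a compact Coxeter simplex of dimension at least two \cite{Vin}. These are triangles of area at least $\pi/42$ and finitely many other simplices, so the inradius $\varrho$ is bounded below by an absolute constant. The incenter has the form $o=\sum c_i\alpha_i$, where the $\alpha_i$ are the roots of the walls and $\sum|c_i|=1/\sinh\varrho$. Hence $1\leq|\ip qo|\leq\sinh\e/\sinh\varrho$, which is false for small $c$.
\end{proof}

\begin{definition}
An element of $\Gamma$ is \emph{basic} if it lies in a finite subgroup generated by reflections.
\end{definition}

\begin{lemma}\label{basic}
Let $t\geq L$. An element $g$ of a tame subgroup with $d(x,gx)\leq t$ is a product of basic elements, each moving $x$ by $O(t)$.
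\end{lemma}

\begin{proof}
We may assume we are in case (2). Write $g=wf$ with $w\in W_0$ and $f\in F$. Let $q=\pi x$ and choose $P$ to contain $q$. Then $d(q,wq)=d(q,gq)\leq t$.

If $w\neq1$, some wall of $P$ separates $P$ from $wP$. This wall is within $d(q,wq)$ of $q$. Its reflection $s$ shortens $w$ in the Coxeter generators, and $d(q,swq)\leq d(q,wq)$. By induction, $w$ is a product of reflections in walls of $P$ within $d(q,wq)$ of $q$.

If $d(q,wq)\leq\e$, then $g$ is basic by Proposition \ref{walls}. Otherwise \eqref{proj} gives $h(x)\leq t/2+\log(4/\e)=O(t)$. Then $f$ and all these reflections move $x$ by $O(t)$.
\end{proof}

The next lemma shows that a basic element is a product of nearby reflections at suitably chosen points.

\begin{lemma}\label{sigma}
For every basic $g$ there is a finite set $\Sigma(g)$ of reflections with the following properties.
\begin{enumerate}
\item For every $x\in X$, the mirrors of $\Sigma(g)$ are within $d(x,gx)$ of $x$.
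\item If $x$ lies in the core of a tame set containing $\Sigma(g)$, then $g$ is a product of reflections whose mirrors are within $d(x,gx)+O(L)$ of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite reflection group containing $g$, and a point $p$ that it fixes. Let $z$ be the component of $x$ in $p^\perp$, and put $b=|z-gz|$. The real part of $\ip{gx}x$ is $-1-b^2/2$, so
$$b\leq2\sinh\big(d(x,gx)/2\big)\leq\sinh d(x,gx).$$
We treat the irreducible factors in Theorem \ref{ST} one at a time, and write $g$ and $z$ for the components in the factor at hand. For (2) it is enough to write $g$ as a product of reflections whose roots satisfy $|\ip z\alpha|=O(\mu b)$.

An exceptional factor contributes nothing to $\Sigma(g)$. There are only finitely many such groups, so the projection of $z$ to the image of $g-1$ has norm $O(b)$. By Theorem \ref{St}, $g$ is a product of reflections with roots in this image.

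For a factor $G(m,m',N)$, write $ge_i=u_ie_{\tau(i)}$, so that $|u_iz_i-z_{\tau(i)}|\leq b$. For each $i$ with $\tau(i)\neq i$, put into $\Sigma(g)$ the reflection $s_i$ of order two with root
$$\alpha_i=(e_i-u_ie_{\tau(i)})/\sqrt2.$$
Then $|\ip z{\alpha_i}|\leq b$, which proves (1).

For a cycle $B$ of $\tau$ put $u_B=\prod_{i\in B}u_i$. Label it as $1\mapsto2\mapsto\dots\mapsto\ell\mapsto1$. Then $s_1s_2\cdots s_{\ell-1}$ agrees with $g$ on $e_1,\dots,e_{\ell-1}$. On the coordinates in $B$, the element $g$ is therefore this product times the diagonal matrix whose only nontrivial entry is $u_B$, in position $\ell$. Any element of $B$ can be given the label $\ell$.

We claim that every cycle with $u_B\neq1$ contains an index $i$ with $|z_i|\leq\mu b$. Granting this, $g$ is a product of members of $\Sigma(g)$ and one diagonal element of $G(m,m',N)$ supported on such indices. By Theorem \ref{St}, the diagonal element is a product of reflections whose roots are supported on these indices. These roots satisfy $|\ip z\alpha|\leq2\mu b$, and (2) follows.

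To prove the claim, let $z_B$ be the component of $z$ in $\C^B$.

\textbf{Case 1:} $\ell\leq2$. Then $g^\ell$ acts on $\C^B$ as the scalar $u_B$. Thus $|1-u_B|\,|z_B|\leq2b$, while $|1-u_B|\geq4/\mu$.

\textbf{Case 2:} $\ell\geq3$. After rescaling the $e_i$ by unit scalars, the roots $\alpha_i$ with $i\in B$ are proportional to
$$e_1-e_2,\quad\dots,\quad e_{\ell-1}-e_\ell,\quad e_\ell-u_Be_1.$$
They span $\C^B$, and the corresponding $s_i$ form a connected subset of the tame set in (2). If their mirrors contain the core, then $z_B=0$. Otherwise they all lie in the real component $\Phi_0$. The product of their inner products around the cycle is then real, so $u_B=-1$. Since $x$ lies in the core, $z_B$ is a scalar multiple of a real vector, and we may assume it is real. Consecutive terms of the real sequence $z_1,\dots,z_\ell,-z_1$ differ by at most $b$, so one of them has absolute value at most $b$.
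\end{proof}

\begin{lemma}\label{two}
Let $W$ be tame, $q\in Z$ and $t>0$. There are points $a,b$ within $t+1$ of $q$ such that $d(a,wb)\geq2t-O(L)$ for all $w\in W$.
\end{lemma}

\begin{proof}
In case (2), choose $P$ to contain $q$. By Proposition \ref{walls}, $P$ is not contained in the $\e$-ball about $q$, so there is $q'\in P$ with $d(q,q')=\e$. Then $d(q,wq')\geq\e$ for all $w\in W$. Take $a$ and $b$ of height $t$ with $\pi a=q$ and $\pi b=q'$, and apply \eqref{proj}.

In case (1), there are unit vectors $z,z'\in q^\perp$ with $|\ip z{wz'}|\leq1-c'$ for all $w\in W$, where $c'>0$ is absolute. If $q^\perp$ is reducible, take them in orthogonal invariant subspaces. For $G(m,m',N)$ with $m\geq2$, take $e_1$ and $N^{-1/2}\sum e_i$. For $G(1,1,N)$, take a root and the normalized projection of $e_1$. For each of the finitely many exceptional groups, any $z'$ not proportional to a vector of $Wz$ will do. Here we use $n\geq2$. Now put $a=q\cosh t+z\sinh t$ and $b=q\cosh t+z'\sinh t$. Then $|\ip a{wb}|\geq c'\cosh^2t$.
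\end{proof}

Consider the following condition on $\Gamma$:
\begin{equation}\tag{$T_R$}
\text{every set of reflections whose mirrors meet a common $R$-ball is tame.}
\end{equation}
Our main technical step is the following.

\begin{proposition}\label{closure}
There is an absolute constant $C_1$ with the following property. Suppose that $t\geq L$ and that $(T_R)$ holds with $R\geq C_1t$. Then, for each $x\in X$, all elements of tame subgroups that move $x$ by at most $t$ lie in a single tame subgroup.
\end{proposition}

\begin{proof}
By Lemma \ref{basic}, it suffices to find a tame subgroup containing a given finite symmetric set $S_0$ of basic elements that move $x$ by at most $r$. Here $r$ is a large absolute multiple of $t$.

Suppose that $\langle S_0\rangle$ is finite, and let $p$ be a fixed point. By Theorem \ref{St}, every element of $S_0$ is a product of reflections fixing $p$, and these reflections form a tame set. So assume that $\langle S_0\rangle$ is infinite.

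For a finite set $S$ let $D(S)=\inf_y\max_{g\in S}d(y,gy)$. Define
$$S_{j+1}=S_j\cup\{sgs^{-1}: s\in S_0,\ g\in S_j\}.$$
These sets consist of basic elements, and $D(S_{j+1})\leq3D(S_j)$. If the $D(S_j)$ were bounded, then by cocompactness so would be the cardinalities $|S_j|$. Then $\langle S_0\rangle$ would be generated by a finite conjugation-invariant set of torsion elements, and would be finite by Dietzmann's lemma. So some $S=S_j$ satisfies $r\leq D(S)\leq3r$. Choose $y$ with $d(y,gy)\leq4r$ for all $g\in S$.

Let $\Phi$ and $\Phi'$ consist of the reflections whose mirrors are within $4r$ and $8r$ of $y$ respectively. Both are tame; let $Z$ and $Z'$ be their cores. For $g\in S$ we have $\Sigma(g)\subset\Phi\subset\Phi'$ and $g\Phi g^{-1}\subset\Phi'$.

We claim that one of $Z,Z'$ is within $100r$ of $y$. Suppose not. Using Proposition \ref{nested}, fix $a\in Z\cap Z'$. Let $y'\in[y,a]$ be the point at distance $40r$ from $y$, and let $y''$ be the midpoint of $[y,y']$. Given $g\in S$, choose $b\in gZ\cap Z'$, again by Proposition \ref{nested}. Since $[a,b]\subset Z'$ and $[ga,b]\subset gZ$, the Gromov products satisfy
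$$(a|b)_y\geq100r-O(1),\qquad(ga|b)_{gy}\geq100r-O(1).$$
Hence $(a|ga)_y\geq96r-O(1)$. So $y'$ is within $O(1)$ of the point of $[y,ga]$ at distance $40r$ from $y$. By convexity of the metric, that point is within $8r$ of $gy'\in[gy,ga]$. Thus $g$ moves both $y$ and $y'$ by at most $9r$.

Let $o$ be a fixed point of $g$. The point $y''$ is within $O(1)$ of a point $v\in[o,e]$, for some $e\in\{y,y'\}$, and $d(v,e)\geq20r-O(1)$. The triangle $o,e,ge$ is isosceles with base at most $9r$, so $d(v,gv)=O(1)$. Therefore $d(y'',gy'')=O(1)$ for every $g\in S$. This contradicts $D(S)\geq r$ and proves the claim.

Choose $q\in Z\cup Z'$ within $100r$ of $y$. Each $g\in S$ moves $q$ by $O(r)$. By Lemma \ref{sigma}(2), it is a product of reflections whose mirrors are within $O(r)$ of $q$. By $(T_R)$ all these reflections generate a tame subgroup, and this subgroup contains $S_0$.
\end{proof}

\begin{proposition}\label{fails}
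There is an absolute constant $C_2$ such that $(T_R)$ fails for $R=C_2L$.
\end{proposition}

\begin{proof}
Suppose that $(T_R)$ holds with $R=C_2L$. We will apply Proposition \ref{closure} only with $t=O(L)$, which is allowed when $C_2$ is large.

\textbf{Step 1: a $2$-complex.} Fix an absolute constant $\rho$ that is large compared with the error in \eqref{four}. Choose a $\Gamma$-invariant set $\mathcal V\subset X$ of points with trivial stabilizer, finite modulo $\Gamma$, such that every point of $X$ is within $1$ of $\mathcal V$. Form the graph on $\mathcal V$ with one edge for each ordered pair of points at distance at most $\rho$. Two vertices at distance at most $j(\rho-2)$ are joined by a path of at most $j$ edges.

Let $K^{(1)}$ be the quotient of this graph by $\Gamma$. A closed edge path in $K^{(1)}$ lifts to a sequence $x_0,\dots,x_\ell=gx_0$, and we call $g$ its \emph{holonomy}. It is well defined up to conjugacy. Let $K$ be the finite complex obtained by attaching a $2$-cell along every closed edge path of length at most $32$ whose holonomy lies in a tame subgroup. The trivial subgroup counts as tame.

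\textbf{Step 2: a closed path with holonomy in a tame subgroup $W$ has area at most its length.} This is clear for length $\ell\leq32$. For $\ell>32$ we shorten the path using one $2$-cell, keeping the holonomy in $W$. Extend the lift by $x_{i+\ell}=gx_i$, and let $\pi$ and $h$ refer to the core of $W$. The heights $h(x_i)$ are periodic.

Suppose first that the maximal height is at least $3\rho$ and is attained at $x_i$. Put $o=\pi x_i$. By \eqref{proj}, the points $\pi x_{i\pm2}$ are within $1$ of $o$, so $d(x_{i\pm2},o)\leq d(x_i,o)+1$. By \eqref{four},
$$d(x_{i-2},x_{i+2})\leq2\rho+O(1)\leq3(\rho-2).$$
So four edges can be replaced by at most three, across a $2$-cell with trivial holonomy.

Suppose now that all heights are less than $3\rho$. Let $p_i\in P$ be the point $W$-equivalent to $\pi x_i$. The sequence $p_i$ is periodic and $d(p_i,p_{i+1})\leq\rho$. Choose $i$ maximizing the distance from $p_i$ to a fixed point of $P$. By \eqref{four}, $d(p_{i-8},p_{i+8})\leq8\rho+O(1)$. Hence for some $w\in W$,
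$$d(x_{i-8},wx_{i+8})\leq14\rho+O(1)\leq15(\rho-2).$$
So sixteen edges can be replaced by at most fifteen, across a $2$-cell with holonomy in $W$.

\textbf{Step 3: a global isoperimetric inequality.} By Step 2, closed paths with trivial holonomy are null-homotopic, so $\pi_1(K)$ is a quotient of $\Gamma$. Each reflection moves some point of $\mathcal V$ by at most $2$, so it is trivial in $\pi_1(K)$. Since $\Gamma$ is generated by reflections, $K$ is simply connected.

A closed path of length $\ell$ and area $A$ bounds a van Kampen diagram with at most $\ell+32A$ edges. This gives the following fact.
\begin{itemize}
\item[$(*)$] The holonomy of the path, computed at $x_0$, is a product of elements of tame subgroups, each moving $x_0$ by $O(\ell+A)$.
\end{itemize}

Let $A_0$ be given by Lemma \ref{LG} with $m=32$, and take a minimal diagram of area at most $A_0$. Each of its disc components is minimal and has boundary length at most $32A_0$. By $(*)$ and Proposition \ref{closure}, the holonomy of that boundary lies in a tame subgroup. By Step 2, the area of the component is at most its boundary length. Summing over the components verifies the hypothesis of Lemma \ref{LG}.

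So every closed path of length $\ell$ has area $O(\ell)$. Consequently $K^{(1)}$ is Gromov hyperbolic with an absolute constant \cite[III.H.2.9]{BH}. The geodesic space $Y=X/\Gamma$ is quasi-isometric to $K^{(1)}$ with absolute constants, so it too is Gromov hyperbolic with an absolute constant.

\textbf{Step 4: the contradiction.} Since $Y$ is compact, we can choose $x\in X$ whose image is as far as possible from a base point of $Y$. By the four point condition in $Y$, there is an absolute constant $\Delta$ such that
\begin{equation}\label{dead}
d_Y(a,b)\leq\max\{d(a,x),d(b,x)\}+\Delta\qquad\text{for all }a,b\in X.
\end{equation}
Let $t$ be a large absolute multiple of $L$. Every $g\in\Gamma$ with $d(x,gx)\leq8t$ is the holonomy of a closed path of length $O(t)$, based at a point of $\mathcal V$ within $1$ of $x$. This path has area $O(t)$. By $(*)$ and Proposition \ref{closure}, all such $g$ lie in one tame subgroup $W$. Therefore
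$$d_Y(a,b)=\min_{w\in W}d(a,wb)\qquad\text{for all $a,b$ within $2t$ of $x$.}$$

Let $\pi$ and $h$ refer to the core of $W$. If $h(x)\geq\Delta+1$, take the two points $a,b$ at distance $\Delta+1$ from $x$ on the geodesic through $x$ and $\pi x$. Since $h$ is $W$-invariant, $d_Y(a,b)\geq2\Delta+2$, contradicting \eqref{dead}. If $h(x)<\Delta+1$, Lemma \ref{two} with $q=\pi x$ gives points $a,b$ within $t+\Delta+2$ of $x$ such that $d_Y(a,b)\geq2t-O(L)$. This contradicts \eqref{dead} by our choice of $t$.
\end{proof}

We can now finish the proof of Theorem \ref{main1} by cutting a non-tame set down to eight reflections. From here on we identify reflections with their roots when convenient.

Let $R=C_2L$, and let $\Phi$ be a non-tame set whose mirrors meet an $R$-ball. Inner products of its roots have absolute value at most $M=\cosh2R$, and we may assume $M\geq2$. Some component of $\Phi$ generates an infinite group. Call this component $\Phi_1$, and let $W_1$ be the linear group it generates.

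For a root $\beta$ put $f(\beta)=\max_{\alpha\in\Phi_1}|\ip\beta\alpha|$. We show that $f$ is unbounded on the orbit $W_1\Phi_1$. Let $g\in W_1$ be loxodromic, with expanding and contracting null eigenvectors $\xi^+$ and $\xi^-$. Neither vector is fixed by $W_1$, so there are $\alpha',\alpha''\in\Phi_1$ with $\ip{\alpha'}{\xi^-}\neq0$ and $\ip{\alpha''}{\xi^+}\neq0$. Then $|\ip{g^j\alpha'}{\alpha''}|\to\infty$.

On the other hand, $f\leq M$ on $\Phi_1$, and $f(s\beta)\leq(1+2M)f(\beta)$ for $s\in\Phi_1$. Applying generators one at a time, we find $\beta\in W_1\Phi_1$ with $2\leq f(\beta)\leq5M$. Fix $\alpha\in\Phi_1$ and scale $\beta$ so that $\ip\alpha\beta=-f(\beta)$. The vector
$$q=(\alpha+\beta)/\sqrt{2f(\beta)-2}$$
is a point of $X$ in the span of $\Phi_1$. Since $\Phi$ is not tame, it follows that $\Phi_1$ is not real.

Let $\Psi$ be the set of all reflections whose roots have inner products of absolute value at most $5M$ with both $\alpha$ and $\beta$. Their roots have inner product at most $8M$ in absolute value with $q$, so their mirrors are within $O(L)$ of $q$. The component $\Psi_0$ of $\alpha$ contains $\beta$ and $\Phi_1$, so it is not real.

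Every vertex of $\Psi_0$ is within graph distance two of $\{\alpha,\beta\}$. Indeed, suppose that $\gamma_1,\gamma_2,\gamma_3$ is a path with $\gamma_i$ at distance $i$ from this pair. Reflect $\gamma_1$ in $\gamma_2$. The resulting root has the same inner products with $\alpha$ and $\beta$ as $\gamma_1$, and it is not orthogonal to $\gamma_3$. This is a contradiction.

So $\Psi_0$ has a spanning tree in which every vertex is within three of $\alpha$. Scale the roots so that the inner products along the edges of this tree are real. Since $\Psi_0$ is not real, either some vertex has order at least three, or some edge has a non-real inner product. Let $\Theta$ consist of $\beta$ and the tree paths from $\alpha$ to this vertex, or to both ends of this edge. Then $\Theta$ is connected, is not real, and has at most eight elements. The mirrors of $\alpha$ and $\beta$ are at positive distance.

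Finally, suppose that $\alpha,\beta,\gamma$ generate a virtually solvable group for every $\gamma\in\Theta$. These groups are then virtually cyclic, so every member of $\Theta$ preserves the axis of a loxodromic element of the group generated by $\alpha$ and $\beta$. A reflection that preserves a geodesic does one of two things. It may fix the geodesic pointwise, in which case its root is orthogonal to the span of the geodesic. Otherwise it has order two and has a root tangent to the geodesic. Roots of the two kinds are orthogonal to each other, and $\alpha,\beta$ are not both of the first kind. So the connected set $\Theta$ consists of reflections of the second kind, and is real. This contradiction completes the proof. \qed

\section{Proofs of Theorems \ref{main0} and \ref{main2}}

We will use two results about heights. For a finite set $S$ of complex matrices, its joint spectral radius $\mathcal R(S)$ equals $\limsup_j\lambda_j^{1/j}$, where $\lambda_j$ is the largest absolute value of an eigenvalue of a product of $j$ elements of $S$.

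\begin{theorem}[Breuillard \cite{Bre}]\label{gap}
For each $D$ there is $\e_D>0$ with the following property. Let $E$ be a number field and $S\subset\mathrm{GL}_D(E)$ a finite set. Suppose that $\langle S\rangle$ is not virtually solvable, and that all eigenvalues of its elements are algebraic integers. Then
$$\sum_{\sigma:E\to\C}\log^+\mathcal R(\sigma S)\geq\e_D\,[E:\Q].$$
\end{theorem}

\noindent This is the integral case of the height gap theorem. We apply it in the same way as \cite{FHR} does to prove the arithmetic Margulis lemma.

\begin{theorem}[Dobrowolski \cite{Dob}]\label{dob}
There is $c_0>0$ such that the logarithmic Mahler measure of a nonzero algebraic integer of degree $D$ which is not a root of unity is at least $c_0/D$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main0}]
Let $\Gamma$ be an arithmetic lattice generated by reflections, with adjoint trace field $k$ of degree $d$. It lies in the $k$-points of the adjoint unitary group of a central simple algebra with involution over a CM extension $E/k$. A reflection is represented by an element of this algebra with two eigenvalues, of multiplicities $n$ and $1$. Since $n\geq2$, both eigenvalues lie in $E$. The algebra thus has an element of rank one, and so is split.

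Hence $\Gamma$ is commensurable with the integral unitary group of a Hermitian form over $E$ that is definite at all archimedean places but one. The lifts of its reflections are matrices over $E$. If $k=\Q$, the form is isotropic and $\Gamma$ is not cocompact. So we may assume that $k\neq\Q$, and then $\Gamma$ is cocompact.

An element of the linear group generated by the reflections has determinant a root of unity, and some power of it is a scalar multiple of an invertible integral matrix. Its eigenvalues are therefore algebraic integers. For reflections $s_1,\dots,s_j$ with eigenvalues $\zeta_i$ and roots $\alpha_i$, the \emph{cyclic product}
$$\kappa=\ip{\alpha_2}{\alpha_1}\ip{\alpha_3}{\alpha_2}\cdots\ip{\alpha_1}{\alpha_j}$$
lies in $E$, and $\kappa\prod(\zeta_i-1)=\operatorname{tr}\prod(s_i-1)$ is an algebraic integer. By the Cauchy--Schwarz inequality, $\kappa$ has absolute value at most $1$ at every definite place.

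We next show that $\Gamma$ is $\mu$-separated with $\mu=O(d^2)$. A root of unity of degree at most $2d$ has order $O(d^2)$, which bounds the orders of the reflections. The product of two reflections of order two, with roots $\alpha$ and $\beta$, has eigenvalues $\lambda,\lambda^{-1},1,\dots,1$, where
$$\lambda+\lambda^{-1}=4|\ip\alpha\beta|^2-2\in k.$$
If the product has finite order, that order is therefore $O(d^2)$. Otherwise we may take $\log\lambda=2d(H_\alpha,H_\beta)$. The conjugates of $\lambda$ other than $\lambda^{\pm1}$ lie on the unit circle, so $\log\lambda\geq c_0/2d$ by Theorem \ref{dob}.

Let $\Theta$ be given by Theorem \ref{main1}, and let $S\subset\Theta$ be the triple that generates a group which is not virtually solvable. The span of the three roots is defined over $E$. It contains a negative vector, so it is nondegenerate, and $\langle S\rangle$ acts faithfully on it. We can thus apply Theorem \ref{gap} with $D\leq3$. Only the two embeddings at the indefinite place contribute to the sum. There the logarithm of the spectral radius of an element is its translation length, and $S$ moves some point by $O(\log d)$. We conclude that $d=O(\log d)$. So $d$ and $\mu$ are bounded by absolute constants.

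It follows that the cyclic products of length at most eight in $\Theta$ have bounded degree, bounded denominator and bounded conjugates. They therefore belong to a finite set of algebraic numbers that does not depend on $\Gamma$ or $n$. The same holds for the eigenvalues $\zeta$ of the members of $\Theta$.

Let $\alpha,\beta\in\Theta$ have mirrors at positive distance. The cyclic product $|\ip\alpha\beta|^2\in k$ is greater than $1$, and it is at most $1$ under every other embedding of $k$. Hence it generates $k$. Since $\Theta$ is not real, some eigenvalue $\zeta$ or some cyclic product of length at most eight is not real, and this number generates $E$ over $k$. So there are finitely many possibilities for $k$ and for $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Here $C_n$ denotes various constants depending only on $n$. Let $k$ be the adjoint trace field and $d$ its degree. The group $\Ad\,\Gamma$ is defined over $k$.

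By work of Simpson, Esnault--Groechenig and Baldi--Ullmo \cite{Sim,EG,BU}, the eigenvalues of $\Ad\,\Gamma$ are algebraic integers. Moreover, on a subgroup of finite index, each Galois conjugate is the monodromy of a polarized complex variation of Hodge structure. The period maps are $C_n$-Lipschitz by the Schwarz lemma \cite{GS}. So for every $\sigma$ and every $g\in\Gamma$, the logarithm of the spectral radius of $\sigma(\Ad\,g)$ is at most $C_n$ times the translation length of $g$. It is zero for all but $\nu$ of the embeddings $\sigma$.

A reflection with eigenvalue $\zeta$ has adjoint trace $n^2+n(\zeta+\zeta^{-1})$, so $\zeta$ has degree at most $2d$. A product of two reflections of order two has adjoint trace $(n-1+\lambda+\lambda^{-1})^2-1$, with $\lambda$ as before. So $\lambda$ has degree at most $4$ over $k$. It is also an eigenvalue in the adjoint representation. If $\lambda>1$, its logarithmic Mahler measure is therefore at most $C_n\nu\log\lambda$. By Theorem \ref{dob} and the bound $\nu\leq d$, the lattice $\Gamma$ is $\mu$-separated with $\mu=C_nd^2$.

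Now apply Theorem \ref{gap} to the image under $\Ad$ of the triple given by Theorem \ref{main1}. This gives $d\leq C_n\nu\log(2d)$, and hence $d\leq C_n\nu\log(2\nu)$.
\end{proof}

\end{document}
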